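\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\CD}{\mathscr{D}}
\newcommand{\CF}{\mathscr{F}}
\newcommand{\CG}{\mathscr{G}}
\newcommand{\CR}{\mathscr{R}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Discrete Riesz transforms]{On the $\ell^p$-norm of the discrete Riesz transforms}
\author{Claude}
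\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every dimension $d$ and every $1<p<\infty$ the Riesz transforms of the nearest-neighbour Laplacian on $\Z^d$ have the same $\ell^p$-norm as the classical Riesz transforms on $L^p(\R^d)$. The upper bound is a special case of a sharp inequality for the antisymmetric part of an arbitrary normal Markov operator. It comes from a new inequality for discrete-time martingales, which we obtain by coupling random variables as non-commuting random matrices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

For a function $f$ on $\Z^d$ write $\CD_j f(x) = f(x+e_j)-f(x)$ and $\tilde\CD_j f(x) = f(x)-f(x-e_j)$, and let $\Delta = \sum_{j=1}^d \tilde\CD_j \CD_j$ be the discrete Laplacian. The \emph{discrete Riesz transforms} are the operators
\begin{equation}\label{eq:def}
 \CR_j = \CD_j(-\Delta)^{-1/2}, \qquad \tilde\CR_j = \tilde\CD_j(-\Delta)^{-1/2}.
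\end{equation}
Thus $\CR_j$ is the Fourier multiplier with symbol $(e^{i\xi_j}-1)(\sum_k |e^{i\xi_k}-1|^2)^{-1/2}$. Our aim is to find the norms of these operators on $\ell^p(\Z^d)$. Throughout the paper functions are complex-valued, $1<p<\infty$, $q=p/(p-1)$, $p^*=\max(p,q)$, and
\[
 c_p = \cot\Bigl(\frac{\pi}{2p^*}\Bigr).
\]
S.~Pichorides~\cite{Pic} showed that $c_p$ is the norm of the Hilbert transform $H$ on $L^p(\R)$, and T.~Iwaniec and G.~Martin~\cite{IM} showed that it is also the norm of each Riesz transform on $L^p(\R^d)$. Our first result is the lattice counterpart of the Iwaniec--Martin theorem.

\begin{theorem}\label{thm:lattice}
For all $d\ge 1$, $j=1,\dots,d$ and $1<p<\infty$,
\[
 \|\CR_j\|_{p\to p} = \|\tilde\CR_j\|_{p\to p} = \bigl\|\tfrac12(\CR_j+\tilde\CR_j)\bigr\|_{p\to p} = \cot\Bigl(\frac{\pi}{2p^*}\Bigr).
\]
\end{theorem}

The case $d=1$ is known. There $\CR_1$ is, up to sign, the Riesz--Titchmarsh transform, with kernel $1/(\pi(n+\frac12))$, and the question goes back to E.~C.~Titchmarsh~\cite{Tit}. R.~Ba\~nuelos and M.~Kwa\'snicki proved in~\cite{BK19} that convolution with Hilbert's kernel $1/(\pi n)$ has norm $c_p$. In~\cite{BK24} they obtained the stronger statement for the Riesz--Titchmarsh transform when $p^*$ is an even integer. Z.~Long~\cite{Long} recently proved it for every $p$, and for matrix-valued sequences, using the tracial joint spectral measures of O.~Hein\"avaara~\cite{Hei}.

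For $d\ge 2$, estimates independent of the dimension are due to F.~Lust-Piquard~\cite{LP}; see~\cite{DIPV,JMP,Wro} for other proofs and extensions. Exact norms were found by K.~Domelevo and S.~Petermichl~\cite{DP} for second-order transforms. R.~Ba\~nuelos, D.~Kim and M.~Kwa\'snicki~\cite{BKK} constructed first-order operators on $\Z^d$ with norm $c_p$ from conditioned Brownian motion, but these are different from~\eqref{eq:def}. They conjectured the same norm for the operators obtained by restricting the classical Riesz kernels to $\Z^d$, and J.~Shao, H.~Tang and Z.~Xu~\cite{STX} showed that this fails in high dimensions. As far as we know, the norm of the operators~\eqref{eq:def} had not been determined for any $d\ge2$ and $p\ne2$.

The two usual routes from $\R$ to $\R^d$ are closed on the lattice. The method of rotations, used in~\cite{IM}, needs a homogeneous kernel. The inequality of R.~Ba\~nuelos and G.~Wang~\cite{BW} needs orthogonal martingales, and the martingales built from a random walk lack this orthogonality because they jump; this obstacle is pointed out in~\cite{BK19}. Our route does not use the geometry of $\Z^d$, and it leads to a general theorem about Markov operators.

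Let $(E,\mu)$ be a $\sigma$-finite measure space. We call a bounded operator $P$ on $L^2(\mu)$ an \emph{absolute contraction} if neither $P$ nor $P^*$ increases the $L^1$-norm of any function in $L^1\cap L^2$. By duality and interpolation, $P$ is then a contraction on every $L^p(\mu)$. The main example is the transition operator of a Markov chain with invariant measure $\mu$. For $|z|\le 1$ put
\[
 \ph(z) = \frac{z-\bar z}{\sqrt{4-(z+\bar z)^2}}, \qquad \ph(\pm1)=0,
\]
so that $|\ph|\le1$. If $P$ is normal, that is, $PP^*=P^*P$, then the spectral theorem defines
\[
 \CR_P = \ph(P) = (P-P^*)\bigl(4I-(P+P^*)^2\bigr)^{-1/2}.
\]

\begin{theorem}\label{thm:markov}
If $P$ is a normal absolute contraction and $f\in L^2(\mu)\cap L^p(\mu)$, then
\[
 \|\CR_P f\|_p \le \cot\Bigl(\frac{\pi}{2p^*}\Bigr)\|f\|_p .
\]
No smaller constant works for all such $P$.
\end{theorem}

The theorem applies to every random walk on a countable abelian group or on $\R^d$, and to every conjugation-invariant random walk on a compact group. It also gives the following result, in which the directions transverse to the derivative are governed by an arbitrary symmetric Markov semigroup.

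\begin{corollary}\label{cor:product}
Let $U$ be the operator of composition with an invertible measure-preserving transformation of $(E,\mu)$. Let $L\ge0$ be a self-adjoint operator on $L^2(\mu)$ such that the operators $e^{-tL}$, $t>0$, are absolute contractions commuting with $U$. Put
\[
 \CR_{U,L} = (U-I)(2I-U-U^{-1}+L)^{-1/2},
\]
defined to be zero on the kernel of $2I-U-U^{-1}+L$. Then $\|\CR_{U,L}\|_{p\to p}\le c_p$.

Equality holds if $E=\Z\times G$ with counting measure, $G$ is an amenable graph of bounded degree, $U$ is the shift in the first variable, and $L$ is the nonnegative graph Laplacian of $G$.
\end{corollary}

Here \emph{amenable} means that there are finite sets of vertices $F$ with $|\partial F|/|F|$ arbitrarily small, where $\partial F$ is the set of edges leaving $F$. The operators~\eqref{eq:def} correspond to $G=\Z^{d-1}$. The upper bound also covers the Riesz transform along a central generator $s\ne s^{-1}$ in any Cayley graph. If $U$ is translation by $\eps e_1$ in $\R^d$ and $L=-\eps^2(\partial_2^2+\dots+\partial_d^2)$, then letting $\eps\to0$ recovers the bound of Iwaniec and Martin.

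All of these results rest on one martingale inequality, which plays the part that the Ba\~nuelos--Wang inequality plays for diffusions. Define
\begin{equation}\label{eq:kernels}
 \kappa_n = \begin{cases} 2/(\pi n) & \text{if $n$ is odd,}\\ 0 & \text{if $n$ is even,}\end{cases}
 \qquad\quad
 \rho(m,n) = \frac{\Gamma(1+\frac{m+n}{2})^2}{m!\,n!} \quad (m,n\ge0).
\end{equation}
For a filtration $\CF_0\subset\CF_1\subset\dots\subset\CF_N$ of a probability space, with $\CF_0$ trivial, we write $\ex_l f=\ex(f\mid\CF_l)$ and $\delta_l f=\ex_l f-\ex_{l-1}f$.

\begin{theorem}\label{thm:mart}
For $k=1,\dots,N$, let $f_k\in L^p$ and $g_k\in L^q$ be $\CF_k$-measurable, with $\ex f_k=0$. Set
\begin{equation}\label{eq:form}
 \Lambda = \sum_{j,k=1}^N \kappa_{k-j}\sum_{l=1}^{\min(j,k)} \rho(k-l,j-l)\,\ex\bigl(\delta_l f_k\,\overline{\delta_l g_j}\bigr).
\end{equation}
Then
\begin{equation}\label{eq:mart}
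 |\Lambda| \le c_p \biggl(\sum_{k=1}^N\|f_k\|_p^p\biggr)^{1/p}\biggl(\sum_{j=1}^N\|g_j\|_q^q\biggr)^{1/q}.
\end{equation}
\end{theorem}

Nothing is assumed about the filtration or the jumps. To prove~\eqref{eq:mart} we regard each $f_k$ as a multiplication operator and conjugate it by a random unitary matrix which depends on $k$. This preserves its norm. The unitary matrices are chosen so that, on average, they multiply the $l$-th term of the covariance of $f_k$ and $g_j$ by $\rho(k-l,j-l)$. Then $\Lambda$ becomes an average of one-dimensional Hilbert forms of matrix-valued sequences, and Long's theorem applies. When $f_k$ and $g_k$ are read off a stationary Markov chain, the weights $\rho$ produce exactly the Taylor coefficients of $\ph$.

Several ingredients come from earlier work. Matrices were introduced into the study of discrete Riesz transforms by Lust-Piquard; see~\cite{LP}. Writing a multiplication operator in the basis of characters is the standard link between Fourier and Schur multipliers; see S.~Neuwirth and \'E.~Ricard~\cite{NR}. The passage from martingales to Markov operators follows G.-C.~Rota~\cite{Rota} and E.~M.~Stein~\cite{Stein}, with an average over time as in the transference principle~\cite{CW}. The new steps are the random conjugation and the identification of the operator that it produces.

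We prove Theorem~\ref{thm:mart} in Sections~\ref{sec:matrix} and~\ref{sec:conj}, and Theorem~\ref{thm:markov} in Section~\ref{sec:chain}. Corollary~\ref{cor:product} and Theorem~\ref{thm:lattice} follow in Section~\ref{sec:riesz}, and Section~\ref{sec:limits} comments on the method and its limits. The auxiliary lemmas are collected in Section~\ref{sec:tech}, which also contains a short proof of the case of Long's theorem that we need.

\section{The Riesz transform as an average of matrix Hilbert transforms}
\label{sec:proof}

For a square matrix $A$ we denote by $\|A\|_p=(\tr (A^*A)^{p/2})^{1/p}$ its Schatten norm. This norm is unchanged when $A$ is multiplied on either side by a unitary matrix, and $|\tr(AB^*)|\le\|A\|_p\|B\|_q$. We write $\langle f,g\rangle=\int f\bar g\,d\mu$ and $m\vee n=\max(m,n)$. The functional equation of the gamma function gives
\begin{equation}\label{eq:ratio}
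 \frac{\rho(m,n)}{\rho(m+1,n+1)} = \frac{4(m+1)(n+1)}{(m+n+2)^2}.
\end{equation}
Moreover, $0<\rho\le1$ because $\Gamma$ is log-convex, and $\rho(m+M,n+M)\to1$ as $M\to\infty$ because $\Gamma(M+a)\sim M^a\Gamma(M)$.

\subsection{Matrix-valued sequences and their $\ell^p$ inequalities}
\label{sec:matrix}

The one-dimensional input is the following estimate.

\begin{lemma}[Long~\cite{Long}]\label{lem:long}
If $A_1,\dots,A_N$ and $B_1,\dots,B_N$ are complex square matrices of the same size, then
\[
 \biggl|\sum_{j,k=1}^N \kappa_{k-j}\tr(A_kB_j^*)\biggr| \le c_p\biggl(\sum_{k=1}^N\|A_k\|_p^p\biggr)^{1/p}\biggl(\sum_{j=1}^N\|B_j\|_q^q\biggr)^{1/q}.
\]
\end{lemma}

After even and odd indices are separated, this is Long's bound for the Riesz--Titchmarsh transform of sequences with values in the Schatten class. A proof is included at the end of Section~\ref{sec:tech}, so that our arguments depend only on published results.

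\subsection{Random conjugation, proof of Theorem~\ref{thm:mart}}
\label{sec:conj}

By Lemma~\ref{lem:model} below, we may assume that the probability space is the group $\Omega=(\Z/r\Z)^N$ with the uniform measure, and that $\CF_l$ is generated by the first $l$ coordinates. For $s\in\Omega$ let
\[
 \chi_s(\omega)=e^{2\pi i\, s\cdot\omega/r}, \qquad \hat f(s)=\ex(f\overline{\chi_s}).
\]
For $s\ne0$, let $\lambda(s)$ be the largest index $l$ such that $s_l\ne0$. Then
\begin{equation}\label{eq:diff}
 \delta_l f=\sum_{s:\,\lambda(s)=l}\hat f(s)\chi_s .
\end{equation}
In particular, $\hat f_k(s)\overline{\hat g_j(s)}$ vanishes unless $s\ne0$ and $\lambda(s)\le\min(j,k)$.

For an integer $h\le N$, let $s^{[h]}$ be the list of those coordinates of $s$ whose indices are at least $h$. Thus $s^{[h]}=s$ when $h\le1$. For $s\ne t$ we have
\begin{equation}\label{eq:tails}
 s^{[h]}\ne t^{[h]} \quad\text{if and only if}\quad h\le\lambda(s-t).
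\end{equation}

Fix an integer $M\ge1$. On an auxiliary probability space, with expectation $\ex'$, take independent real random variables $\tau(h,\sigma)$, one for each $h=1-M,\dots,N$ and each possible value $\sigma$ of $s^{[h]}$. Let all of them have the density $1/\cosh(\pi x)$. The characteristic function of this distribution is $1/\cosh(\xi/2)$, so for two different variables $\tau$, $\tilde\tau$ of this family and for $a,b>0$,
\begin{equation}\label{eq:sech}
 \ex'\exp\Bigl(i(\tau-\tilde\tau)\log\frac ab\Bigr)=\frac{1}{\cosh^2(\frac12\log\frac ab)}=\frac{4ab}{(a+b)^2}.
\end{equation}
For $k=1,\dots,N$ and $s\in\Omega$ define the random phases
\[
 \Theta_k(s)=\sum_{h=1-M}^{k}\tau(h,s^{[h]})\log(k-h+1),
\]
and define random matrices, indexed by $s,t\in\Omega$, by
\[
 A_k(s,t)=e^{i\Theta_k(s)}\hat f_k(s-t)e^{-i\Theta_k(t)}, \qquad
 B_k(s,t)=e^{i\Theta_k(s)}\hat g_k(s-t)e^{-i\Theta_k(t)}.
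\]
The matrix $(\hat f_k(s-t))$ represents multiplication by $f_k$ in the orthonormal basis $(\chi_s)$. Hence $A_k$ is unitarily equivalent to the diagonal matrix with entries $f_k(\omega)$, and similarly for $B_k$. For every value of the phases we therefore have
\begin{equation}\label{eq:norms}
 \|A_k\|_p^p=|\Omega|\,\|f_k\|_p^p, \qquad \|B_k\|_q^q=|\Omega|\,\|g_k\|_q^q .
\end{equation}

We now find the mean of
\[
 \tr(A_kB_j^*)=\sum_{s,t\in\Omega}\hat f_k(s-t)\,\overline{\hat g_j(s-t)}\;e^{i\Phi(s,t)},
\]
where $\Phi(s,t)=\Theta_k(s)-\Theta_k(t)-\Theta_j(s)+\Theta_j(t)$. In a non-zero term, $s\ne t$ and $l=\lambda(s-t)\le\min(j,k)$. By~\eqref{eq:tails}, the summands with $h>l$ cancel in $\Theta_k(s)-\Theta_k(t)$ and in $\Theta_j(s)-\Theta_j(t)$, which leaves
\[
 \Phi(s,t)=\sum_{h=1-M}^{l}\bigl(\tau(h,s^{[h]})-\tau(h,t^{[h]})\bigr)\log\frac{k-h+1}{j-h+1}.
\]
Again by~\eqref{eq:tails}, the random variables in this sum are all different members of the family, so they are independent. By~\eqref{eq:sech} and~\eqref{eq:ratio},
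\begin{align*}
 \ex' e^{i\Phi(s,t)} &= \prod_{h=1-M}^{l}\frac{4(k-h+1)(j-h+1)}{(k+j-2h+2)^2}\\
 &=\prod_{h=1-M}^{l}\frac{\rho(k-h,j-h)}{\rho(k-h+1,j-h+1)}=\frac{\rho(k-l,j-l)}{\rho(k+M,j+M)}.
\end{align*}
Each value of $s-t$ occurs $|\Omega|$ times, so~\eqref{eq:diff} and Parseval's identity give
\begin{equation}\label{eq:key}
 \frac{\ex'\tr(A_kB_j^*)}{|\Omega|}=\sum_{l=1}^{\min(j,k)}\frac{\rho(k-l,j-l)}{\rho(k+M,j+M)}\,\ex\bigl(\delta_lf_k\,\overline{\delta_lg_j}\bigr).
\end{equation}
Since $\rho(k+M,j+M)\to1$, it follows that
\[
 \Lambda=\lim_{M\to\infty}\ex'\biggl(\frac1{|\Omega|}\sum_{j,k=1}^N\kappa_{k-j}\tr(A_kB_j^*)\biggr).
\]
By Lemma~\ref{lem:long} and~\eqref{eq:norms}, the modulus of the expression in brackets never exceeds the right-hand side of~\eqref{eq:mart}. This proves Theorem~\ref{thm:mart}.

\subsection{Stationary chains, proof of Theorem~\ref{thm:markov}}
\label{sec:chain}

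For $m,n\ge0$ put
\begin{equation}\label{eq:b}
 b_{mn}=\kappa_{m-n}\bigl(\rho(m,n)-\rho(m-1,n-1)\bigr),
\end{equation}
with the convention that $\rho(m-1,n-1)=0$ if $mn=0$. Clearly $|b_{mn}|\le1$. The next lemma does not require $P$ to be normal.

\begin{lemma}\label{lem:fejer}
Let $P$ be an absolute contraction, let $N\ge1$, and let $f$, $g$ be integrable simple functions. Then
\begin{equation}\label{eq:fejer}
 \biggl|\sum_{m,n=0}^{N-1}\Bigl(1-\frac{m\vee n}{N}\Bigr)b_{mn}\langle P^mf,P^ng\rangle\biggr|\le c_p\|f\|_p\|g\|_q .
\end{equation}
\end{lemma}

\begin{proof}
Given finitely many disjoint sets of finite positive measure, let $\Pi$ be the orthogonal projection onto the span of their indicators. Ordered by inclusion of ranges, these projections converge strongly to $I$ on $L^2(\mu)$, and eventually they fix $f$ and $g$. Thus $(\Pi P\Pi)^mf\to P^mf$ and $(\Pi P\Pi)^ng\to P^ng$ in $L^2(\mu)$. Each $\Pi P\Pi$ can be regarded as an absolute contraction on a finite set. We may therefore assume that $E$ is finite and that all its points have positive measure. Both sides of~\eqref{eq:fejer} are homogeneous of degree one in $\mu$, so we may also assume that $\mu(E)=1$.

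Write $Pf(x)=\sum_yP(x,y)f(y)$. Since $P$ is an absolute contraction, the numbers
\[
 \alpha(x)=\mu(x)-\sum_y\mu(x)|P(x,y)|, \qquad \beta(y)=\mu(y)-\sum_x\mu(x)|P(x,y)|
\]
are nonnegative. The two families have the same sum, say $\gamma$. Let
\[
 Q(x,y)=|P(x,y)|+\frac{\alpha(x)\beta(y)}{\gamma\,\mu(x)},
\]
where the last term is omitted if $\gamma=0$. Then $Q$ is a stochastic matrix with invariant measure $\mu$, and $|P(x,y)|\le Q(x,y)$.

Let $X_1,\dots,X_N$ be the stationary Markov chain with transition matrix $Q$ and distribution $\mu$, and let $W_1$ be an independent symmetric sign. For each pair with $Q(x,y)>0$, fix two points of the unit circle whose midpoint is $P(x,y)/Q(x,y)$. For $k\ge2$ let $W_k$ be one of the two points attached to $(X_{k-1},X_k)$, selected by an independent fair coin. Let $\CF_l$ be generated by $X_1,W_1,\dots,X_l,W_l$, and set
\[
 f_k=W_1\cdots W_k\,f(X_k), \qquad g_k=W_1\cdots W_k\,g(X_k).
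\]
Then $\ex f_k=0$, $\|f_k\|_p=\|f\|_p$ and $\|g_k\|_q=\|g\|_q$. For any function $u$ on $E$ and $k\ge2$ we have $\ex_{k-1}(W_ku(X_k))=Pu(X_{k-1})$, and so
\[
 \ex_lf_k=W_1\cdots W_l\,P^{k-l}f(X_l), \qquad 1\le l\le k,
\]
with the same formula for $g$. Put $C(m,n)=\langle P^mf,P^ng\rangle$. For $1\le l\le\min(j,k)$ we get $\ex(\ex_lf_k\,\overline{\ex_lg_j})=C(k-l,j-l)$, and hence
\[
 \ex\bigl(\delta_lf_k\,\overline{\delta_lg_j}\bigr)=C(k-l,j-l)-C(k-l+1,j-l+1),
\]
where the second term is absent when $l=1$.

In~\eqref{eq:form} substitute $m=k-l$ and $n=j-l$. For given $m$ and $n$, the index $l$ runs from $1$ to $N-m\vee n$. Therefore
\begin{align*}
 \Lambda&=\sum_{m,n=0}^{N-1}\kappa_{m-n}\rho(m,n)(N-m\vee n)\,C(m,n)\\
 &\qquad-\sum_{m,n=0}^{N-2}\kappa_{m-n}\rho(m,n)(N-1-m\vee n)\,C(m+1,n+1)\\
 &=\sum_{m,n=0}^{N-1}(N-m\vee n)\,b_{mn}\,C(m,n).
\end{align*}
Theorem~\ref{thm:mart} gives $|\Lambda|\le c_pN\|f\|_p\|g\|_q$, which is~\eqref{eq:fejer}.
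\end{proof}

Suppose now that $P$ is normal. Apply~\eqref{eq:fejer} to $tP$, where $0<t<1$. The general term is bounded by $t^{m+n}\|f\|_2\|g\|_2$, so we may let $N\to\infty$, and we obtain
\[
 \biggl|\sum_{m,n=0}^\infty b_{mn}t^{m+n}\langle P^mf,P^ng\rangle\biggr|\le c_p\|f\|_p\|g\|_q .
\]
By the spectral theorem there is a complex measure $\nu$ on the closed unit disc such that $\langle\psi(P)f,g\rangle=\int\psi\,d\nu$ for bounded Borel functions $\psi$. In particular, $\langle P^mf,P^ng\rangle=\int z^m\bar z^n\,\nu(dz)$. By Lemma~\ref{lem:series} below, the sum above is equal to $\int\ph(tz)\,\nu(dz)$. As $t\to1$, $\ph(tz)$ converges boundedly to $\ph(z)$ at every point of the closed disc, including $z=\pm1$. Consequently
\[
 |\langle\CR_Pf,g\rangle|\le c_p\|f\|_p\|g\|_q .
\]
Taking the supremum over $g$ proves the inequality of Theorem~\ref{thm:markov} for simple $f$. A general $f\in L^2\cap L^p$ is a limit of simple functions in both norms, so the inequality holds for it too. Optimality of the constant is shown in the next section.

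\subsection{Reduction to the discrete Riesz transforms}
\label{sec:riesz}

Let $U$ and $L$ be as in Corollary~\ref{cor:product}. The operator
\[
 S=\bigl(I+\tfrac14L\bigr)^{-1/2}=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}e^{-t}e^{-tL/4}\,dt
\]
is an average of the operators $e^{-tL/4}$, and so it is a self-adjoint absolute contraction.

We also need a square root of $U$. To get one we pass to the space $E\times\{0,1\}$, whose functions are pairs $(f_0,f_1)$. Let $U$, $L$ and $S$ act on each component, and define
\[
 V(f_0,f_1)=(f_1,Uf_0).
\]
Then $V$ is an invertible isometry of every $L^p$ space, it commutes with $e^{-tL}$, and $V^2=U$. Hence $P=VS$ is a normal absolute contraction.

In the joint spectral representation of $V$ and $L$, write $e^{i\theta}$ for $V$ and $y\ge0$ for $L$. Then $P$ corresponds to $z=e^{i\theta}(1+y/4)^{-1/2}$. We have $z=\pm1$ exactly when $y=0$ and $e^{2i\theta}=1$, and otherwise
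\[
 e^{i\theta}\ph(z)=\frac{2ie^{i\theta}\sin\theta}{\sqrt{4+y-4\cos^2\theta}}=\frac{e^{2i\theta}-1}{\sqrt{2-e^{2i\theta}-e^{-2i\theta}+y}} .
\]
This says that $V\CR_P(f_0,f_1)=(\CR_{U,L}f_0,\CR_{U,L}f_1)$. By Theorem~\ref{thm:markov},
\begin{equation}\label{eq:upper}
 \|\CR_{U,L}\|_{p\to p}\le c_p .
\end{equation}

We turn to the lower bound, which follows from the usual scaling argument. Let $E=\Z\times G$ be as in the second part of Corollary~\ref{cor:product}, and put $T=\frac12(I+U^{-1})\CR_{U,L}$. Since $\|T\|_{p\to p}\le\|\CR_{U,L}\|_{p\to p}$, it is enough to prove that $\|T\|_{p\to p}\ge c_p$.

Let $u$ and $v$ be Schwartz functions on $\R$ whose Fourier transforms have compact support, and let $F$ be a finite non-empty set of vertices of $G$. Take
\[
 f(n,x)=u(\eps n)\mathbf 1_F(x), \qquad g(n,x)=v(\eps n)\mathbf 1_F(x).
\]
For small $\eps>0$, the Poisson summation formula and the spectral theorem give
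\[
 \frac{\eps}{|F|}\langle Tf,g\rangle=\int_{[0,\infty)}\biggl(\frac1{2\pi}\int_\R\frac{i\sin(\eps\xi)\,\hat u(\xi)\overline{\hat v(\xi)}}{\sqrt{4\sin^2(\eps\xi/2)+y}}\,d\xi\biggr)\nu_F(dy),
\]
where $\nu_F$ is the spectral measure of the Laplacian of $G$ for the unit vector $|F|^{-1/2}\mathbf 1_F$. This is a probability measure with mean $|\partial F|/|F|$, and the inner integral is a bounded continuous function of $y\ge0$. Letting $|\partial F|/|F|\to0$, we find that
\begin{multline*}
 \biggl|\frac1{2\pi}\int_\R\sgn(\xi)\cos(\eps\xi/2)\,\hat u(\xi)\overline{\hat v(\xi)}\,d\xi\biggr|\\
 \le\|T\|_{p\to p}\biggl(\eps\sum_n|u(\eps n)|^p\biggr)^{1/p}\biggl(\eps\sum_n|v(\eps n)|^q\biggr)^{1/q}.
\end{multline*}
As $\eps\to0$ this becomes $|\langle Hu,v\rangle|\le\|T\|_{p\to p}\|u\|_p\|v\|_q$. Such functions $u$, $v$ are dense in $L^p(\R)$ and $L^q(\R)$, so $\|T\|_{p\to p}\ge\|H\|_{p\to p}=c_p$ by~\cite{Pic}.

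Corollary~\ref{cor:product} is proved. Since~\eqref{eq:upper} was deduced from Theorem~\ref{thm:markov} without loss, the constant in that theorem is optimal. Finally, take $G=\Z^{d-1}$, a single vertex if $d=1$, and let $U$ be the shift in the $j$-th coordinate of $\Z^d$. Then $\CR_{U,L}=\CR_j$, $U^{-1}\CR_{U,L}=\tilde\CR_j$ and $T=\frac12(\CR_j+\tilde\CR_j)$, and Theorem~\ref{thm:lattice} follows.

\subsection{On the role of matrices, and other directions}
\label{sec:limits}

The matrix $A_k$ in Section~\ref{sec:conj} has the same distribution of eigenvalues as $f_k$ has of values, so the sequence $(A_k)$ is a kind of coupling of the variables $f_k$. No coupling by ordinary random variables has the covariances given by the limit of~\eqref{eq:key}. To see this, let $f_1=f_2=f_3$ be an $\CF_1$-measurable symmetric sign, and let $g_k=f_k$. We would get three signs, of which the $k$-th and the $j$-th differ with probability $\frac12(1-\rho(k-1,j-1))$. Such probabilities obey the triangle inequality, whereas
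\[
 1-\rho(0,2)=\frac12>\Bigl(1-\frac\pi4\Bigr)+\Bigl(1-\frac{9\pi}{32}\Bigr)=\bigl(1-\rho(0,1)\bigr)+\bigl(1-\rho(1,2)\bigr).
\]
This is why our proof uses the matrix-valued Lemma~\ref{lem:long}, although all our theorems concern scalar functions.

On $\R^d$ the Riesz transform in any unit direction has norm $c_p$, by rotation invariance. It is natural to ask whether $\frac12\sum_jv_j(\CR_j+\tilde\CR_j)$ has norm $c_p$ on $\ell^p(\Z^d)$ for every unit vector $v\in\R^d$. Our argument does not decide this, and it does not give the norm of the vector $(\CR_1,\dots,\CR_d)$.

\section{Technical results}
\label{sec:tech}

We begin with the two lemmas quoted in Sections~\ref{sec:conj} and~\ref{sec:chain}.

\begin{lemma}\label{lem:model}
Suppose that~\eqref{eq:mart} holds whenever the probability space is $(\Z/r\Z)^N$, $r\ge2$, with the uniform measure and the coordinate filtration. Then it holds in general.
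\end{lemma}

\begin{proof}
For $1\le l\le N$ let $\CG_l\subset\CF_l$ be generated by the variables $\ex_hf_k$ and $\ex_hg_k$ with $h\le l$ and $k\le N$. Discretising these variables, we find finite $\sigma$-algebras $\CG_l^n$, increasing in $l$ and in $n$, such that $\bigcup_n\CG_l^n$ generates $\CG_l$. Put $f_k^n=\ex(f_k\mid\CG_k^n)$ and $g_k^n=\ex(g_k\mid\CG_k^n)$. For $l\le k$, the martingale convergence theorem gives
\[
 \ex(f_k^n\mid\CG_l^n)=\ex(\ex_lf_k\mid\CG_l^n)\to\ex_lf_k \quad\text{in $L^p$}
\]
as $n\to\infty$, and the same holds for $g_k$ in $L^q$. Both sides of~\eqref{eq:mart} pass to this limit, so it is enough to consider finite $\sigma$-algebras.

The atoms of a finite filtration form a rooted tree of depth $N$, and the measure is determined by the transition probabilities from each atom to its children. Keep $f_k$ and $g_k$ fixed as functions on the tree, except that the mean is subtracted from $f_k$. Then both sides of~\eqref{eq:mart} depend continuously on the transition probabilities, and so we may assume that these are multiples of $1/r$ for some $r\ge2$. The random path in the tree can now be generated by independent uniform variables $\omega_1,\dots,\omega_N\in\Z/r\Z$, where $\omega_l$ selects the child at step $l$. The conditional expectation of a function of the path given $\omega_1,\dots,\omega_l$ equals its conditional expectation given the first $l$ steps. Thus both sides of~\eqref{eq:mart} are unchanged when we pass to $(\Z/r\Z)^N$.
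\end{proof}

\begin{lemma}\label{lem:series}
The coefficients~\eqref{eq:b} satisfy, for $|z|<1$ and $|w|<1$,
\[
 \sum_{m,n=0}^\infty b_{mn}z^mw^n=\frac{z-w}{\sqrt{4-(z+w)^2}} .
\]
\end{lemma}

\begin{proof}
The right-hand side is holomorphic in the bidisc, and by the binomial series it equals
\[
 \frac12\sum_{a=0}^\infty\frac{(2a)!}{16^a\,(a!)^2}\,(z-w)(z+w)^{2a}.
\]
If $m+n$ is even, the coefficient of $z^mw^n$ is zero, and so is $b_{mn}$. Let $m+n=2a+1$. The coefficient of $z^mw^n$ in $(z-w)(z+w)^{2a}$ is $(2a)!\,(m-n)/(m!\,n!)$, so we must show that
\begin{equation}\label{eq:coef}
 b_{mn}=\frac{m-n}{2\,m!\,n!}\Bigl(\frac{(2a)!}{4^a\,a!}\Bigr)^2 .
\end{equation}
By~\eqref{eq:ratio} we have $\rho(m-1,n-1)=4mn(m+n)^{-2}\rho(m,n)$, and by our convention this is also true when $mn=0$. Hence
\[
 b_{mn}=\frac{2}{\pi(m-n)}\,\frac{(m-n)^2}{(m+n)^2}\,\rho(m,n)=\frac{2(m-n)}{\pi(2a+1)^2}\,\frac{\Gamma(a+\frac32)^2}{m!\,n!} .
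\]
Substituting $\Gamma(a+\frac32)=\frac12(2a+1)\sqrt\pi\,(2a)!/(4^aa!)$ gives~\eqref{eq:coef}.
\end{proof}

The rest of this section proves Lemma~\ref{lem:long}. As in~\cite{Long}, the ingredients are Hein\"avaara's theorem and subharmonicity, but the special case that we need admits a short argument.

Hein\"avaara~\cite[Theorem~1.3]{Hei} proved that for any two Hermitian matrices $X$, $Y$ of the same size there is a positive measure $\mu_{X,Y}$ on $\R^2$ such that, for all real $a$ and $b$,
\[
 \|aX+bY\|_p^p=p(p+1)\int_{\R^2}|ax+by|^p\,\mu_{X,Y}(dx,dy).
\]
So the real span of $X$ and $Y$ embeds isometrically in an $L^p$ space, and it inherits Hanner's inequality~\cite{Han}. For $1<p<2$ and $t\in\R$ this reads
\begin{equation}\label{eq:hanner}
 \|Y+tX\|_p^p+\|Y-tX\|_p^p\ge\bigl|\|Y\|_p+t\|X\|_p\bigr|^p+\bigl|\|Y\|_p-t\|X\|_p\bigr|^p .
\end{equation}

\begin{lemma}\label{lem:pencil}
Let $1<p<2$. If $X$ and $Y$ are Hermitian matrices and all eigenvalues of $X-iY$ are real, then $\|Y\|_p\le c_p\|X\|_p$.
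\end{lemma}

\begin{proof}
Put $x=\|X\|_p$ and $y=\|Y\|_p$. If $X=0$, the assumption forces $Y=0$, so let $x>0$. For $z\in\C$ define, using the principal branch,
\[
 u(z)=\re\bigl((|\im z|+i\re z)^p\bigr).
\]
For real $t$ we have $u(tz)=|t|^pu(z)$, $u(t)=\cos(p\pi/2)|t|^p$ and $u(it)=|t|^p$. Also
\begin{equation}\label{eq:lip}
 |u(z)-u(z')|\le p\max(|z|,|z'|)^{p-1}|z-z'| .
\end{equation}
The function $u$ is harmonic off the real axis, and its distributional Laplacian is the positive measure $2p\sin(p\pi/2)|t|^{p-1}dt$ on that axis. Thus $u$ is subharmonic in $\C$.

Let $z_k(\zeta)$ be the eigenvalues of $Y+\zeta X$, counted with multiplicity, and let $v(\zeta)=\sum_ku(z_k(\zeta))$. This function is continuous. Outside a finite set of values of $\zeta$ the eigenvalues can be labelled locally as holomorphic functions, so $v$ is subharmonic there, and by continuity it is subharmonic everywhere. It follows that
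\[
 w(\zeta)=v(\zeta)-u(y+\zeta x)
\]
is subharmonic in the upper half-plane and continuous in its closure.

Let $x_k$ be the eigenvalues of $X$. Gershgorin's theorem, applied in an eigenbasis of $X$, shows that for each $\zeta$ the $z_k(\zeta)$ can be ordered so that $|z_k(\zeta)-\zeta x_k|$ is bounded by a constant independent of $\zeta$. Since $\sum_ku(\zeta x_k)=x^pu(\zeta)=u(\zeta x)$, the estimate~\eqref{eq:lip} gives $w(\zeta)=O(|\zeta|^{p-1})$ as $|\zeta|\to\infty$. For real $t$,
\[
 w(t)+w(-t)=\cos\frac{p\pi}2\,\Bigl(\|Y+tX\|_p^p+\|Y-tX\|_p^p-|y+tx|^p-|y-tx|^p\Bigr)\le0,
\]
by~\eqref{eq:hanner} and because $\cos(p\pi/2)<0$. As $p-1<1$, the Phragm\'en--Lindel\"of principle applies to the subharmonic function $w(\zeta)+w(-\bar\zeta)$ in the upper half-plane, and it yields $w(i)\le0$.

The eigenvalues of $Y+iX=i(X-iY)$ are purely imaginary, so
\[
 0\le v(i)\le u(y+ix)=(x^2+y^2)^{p/2}\cos\bigl(p\arctan(y/x)\bigr).
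\]
The argument of the cosine lies in $[0,\pi)$. Hence $y/x\le\tan(\pi/(2p))=c_p$.
\end{proof}

\begin{lemma}\label{lem:schur}
Let $1<p<\infty$, let $s_1,\dots,s_n$ be real numbers, and let $A$ be a complex $n\times n$ matrix. Then the matrix $A'$ with entries $\sgn(s_a-s_b)A_{ab}$ satisfies $\|A'\|_p\le c_p\|A\|_p$.
\end{lemma}

\begin{proof}
The case $p=2$ is clear. The map $A\mapsto A'$ is self-adjoint for the pairing $\tr(AB^*)$, so by duality we may assume that $p<2$. If $X$ is Hermitian, then so is $Y=iX'$, and $X-iY$ has entries $(1+\sgn(s_a-s_b))X_{ab}$. Once the indices are ordered by the size of $s_a$, this matrix is block triangular with Hermitian diagonal blocks. Its eigenvalues are therefore real, and Lemma~\ref{lem:pencil} gives $\|X'\|_p\le c_p\|X\|_p$. For general $A$, apply this with the list $s_1,\dots,s_n$ repeated twice and with
\[
 X=\begin{bmatrix}0&A\\A^*&0\end{bmatrix}, \qquad X'=\begin{bmatrix}0&A'\\-(A')^*&0\end{bmatrix}.
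\]
Here $\|X\|_p^p=2\|A\|_p^p$ and $\|X'\|_p^p=2\|A'\|_p^p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:long}]
Take an integer $K\ge N$ and let $\theta_a=2\pi a/K$ for $a=1,\dots,K$. The $K\times K$ matrices $\Pi_k$ with entries $K^{-1}e^{ik(\theta_a-\theta_b)}$, $k=1,\dots,N$, are mutually orthogonal projections of rank one. So the block matrices $A=\sum_k\Pi_k\otimes A_k$ and $B=\sum_j\Pi_j\otimes B_j$ satisfy
\[
 \|A\|_p^p=\sum_k\|A_k\|_p^p, \qquad \|B\|_q^q=\sum_j\|B_j\|_q^q .
\]
Let $\tilde A$ be obtained by multiplying the $(a,b)$ block of $A$ by $\sgn\sin(\theta_a-\theta_b)$. If $\theta_a=s_a+\pi n_a$ with $s_a\in[0,\pi)$ and $n_a\in\Z$, then
\[
 \sgn\sin(\theta_a-\theta_b)=(-1)^{n_a}\sgn(s_a-s_b)\,(-1)^{n_b}.
\]
The outer signs amount to a unitary conjugation, so Lemma~\ref{lem:schur} gives $\|\tilde A\|_p\le c_p\|A\|_p$. Thus $|\tr(\tilde AB^*)|\le c_p\|A\|_p\|B\|_q$. On the other hand,
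\[
 \tr(\tilde AB^*)=\sum_{j,k=1}^N\biggl(\frac1K\sum_{a=1}^Ke^{i(k-j)\theta_a}\sgn\sin\theta_a\biggr)\tr(A_kB_j^*).
\]
As $K\to\infty$, the expression in brackets tends to
\[
 \frac1{2\pi}\int_0^{2\pi}e^{i(k-j)\theta}\sgn\sin\theta\,d\theta=i\kappa_{k-j},
\]
and the lemma follows.
\end{proof}

\end{document}
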